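\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
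\newcommand{\fm}{\mathfrak m}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Ann}{\on{Ann}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\ord}{\on{ord}}
\newcommand{\tor}{\on{tor}}

\begin{document}

\title{Hecke modifications and ordinary elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\ssec{}
We compute the probability that an elliptic surface over a fixed, sufficiently large, finite field is ordinary. We begin by describing the question.

Let $q$ be a power of a prime $p\geq 5$, and let $K=\BF_q(t)$. An elliptic curve $\CA$ over $K$ has a minimal equation
$$y^2=x^3+Ax+B,$$
where $A$ and $B$ are binary forms of degrees $4d$ and $6d$. The integer $d$ is the height of $\CA$, and we assume $d\geq 1$. Let $\CS\to\BP^1$ be the minimal regular model. Frobenius acts on the $(d-1)$-dimensional space $H^2(\CS,\CO_\CS)$, and we write $a(\CA)$ for its corank. The surface $\CS$ is called {\it ordinary} if $a(\CA)=0$.

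This condition determines the Newton polygon of the $L$-function of $\CA$. It also implies the vanishing of the Iwasawa invariant $\mu(\CA)$ of the $p^\infty$-Selmer group over the unramified $\BZ_p$-extension of $K$. The question is the following:

\medskip
\hskip0.5cm{\it If $K$ is fixed and $d\to\infty$, does $a(\CA)$ have a limiting distribution, and what is it?}

\ssec{}
Questions of this kind were raised for families of curves by Cais, Ellenberg and Zureick-Brown \cite{CEZB}. They proposed a random model and found numerically that natural families need not follow it. Sankar \cite{San} treated Artin--Schreier curves, and superelliptic curves in characteristic $2$. Garton, Thunder and Weir \cite{GTW} found the distribution of $a$-numbers for the curves $y^2=f(x)$, with $f$ cube-free, in characteristic $3$. In that case the Hasse--Witt matrix is linear in $f$.

For elliptic surfaces the known results are geometric. Lai, Longhi, Suzuki, Tan and Trihan \cite{LLSTT} identified $\mu(\CA)$ with the dimension of the Tate--Shafarevich group, a notion introduced by Ulmer \cite{Ul}. They proved that it vanishes on a dense open subset of the moduli space of curves of a given height. Tan, Trihan and Tsoi \cite{TTT} treat the semistable locus, in connection with the Iwasawa main conjecture.

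Zariski density controls the limit $q\to\infty$ for fixed $d$. It does not give a positive proportion of the curves over any one field $K$. To our knowledge, such a proportion has not been obtained before, and neither has a limit law for $a(\CA)$.

\ssec{}
We answer the question for every $p\geq 5$ and all $q\geq q_0(p)$. For example, the proportion of semistable curves of height $d$ whose surface is ordinary tends to
\begin{equation}\label{ordinary}
\prod_{i=1}^{p-2}(1-q^{-i})\cdot\prod_v\Bigl(1-\frac{\sigma_v}{q_v^{\,p-1}(q_v+1)}\Bigr).
\end{equation}
Here $v$ runs over the places of $K$, $q_v$ is the size of the residue field, and $\sigma_v$ is the number of supersingular $j$-invariants in that field. Among all elliptic curves over $K$, those with $\mu=0$ have lower density at least $1-q^{-1}-q^{-2}-O_p(q^{-4})$.

These statements follow from a finer one. The number $a(\CA)$ can be read off from a vector bundle of rank $p-1$ on $\BP^1$. We prove that, in each degree, a bundle occurs with frequency inversely proportional to the number of its automorphisms.

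We do not treat small $q$, and we do not show that $\mu=0$ holds with density one.

\ssec{}
The bundle is built from the Hasse invariant $H(A,B)$, a form of degree $(p-1)d$. For $p\geq 13$ the forms that occur lie in a subvariety whose codimension grows linearly with $d$. So a count of all forms of this degree gives no information.

We proceed as follows. A zero of $H(A,B)$ at a point $x$ exhibits our bundle as a Hecke modification of another one, in a preferred direction. We force such zeros at many points, and then replace the preferred directions by random ones. A long sequence of random modifications is easily seen to equidistribute.

We cannot directly control the effect of either operation at a single point, because the relevant family degenerates in bounded codimension. However, the iterated finite difference over $e$ points is governed by the locus where it degenerates at all $e$ points, and this has codimension at least $4e$. Thus all finite differences of high order are small, and that suffices to recover the original count by interpolation.

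Several ingredients have precedents. The translation into vector bundles is the analogue of the use of heights of subspaces in \cite{GTW}. Bounding cohomology by the dimension of a singular locus goes back to Hooley and Katz \cite{Ho}. The passage to a fixed large field through exponential bounds on Betti numbers is as in \cite{EVW,ST,Saw}. Our local model uses Weierstrass preparation in the manner of Drinfeld \cite{Dr}. Forcing zeros is a geometric analogue of conditioning on divisibility by a small prime, as in Elliott's inequality.

\section{Background and overview}

\ssec{Notation and conventions}
Put $n=p-1$. Let $X$ and $Y$ be projective lines with coordinates $t$ and $s$. Let $\Fr:X\to Y$ be the map $s=t^p$, and let $\omega$ be the canonical bundle of $Y$. Put
$$\CW=\Fr_*(\CO(4d)\oplus\CO(6d)),\qquad \CV=\Fr_*\CO(nd).$$
We regard $W=H^0(Y,\CW)$ as an affine space of dimension $N=10d+2$, with points $w=(A,B)$. The group $\BG_m$ acts on $A$ and $B$ with weights $2$ and $3$.

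For a coherent sheaf $\CE$ on $Y$, let $\tor(\CE)$ be the degree of its torsion subsheaf, and let $\ol\CE$ be its torsion-free quotient. The {\it spread} of $\bigoplus\CO(e_i)$ is $\max e_i-\min e_i$.

Constructible sheaves have $\ol{\mathbb Q}_\ell$-coefficients, $\ell\neq p$, and their cohomology is geometric. We use the standard properties of the perverse t-structure \cite[Sect.~4]{BBD}. We fix a non-trivial character $\psi$ of $\BF_p$, extend it to finite extensions by the trace, and write $\CL_\psi$ for the Artin--Schreier sheaf.

\ssec{The Hasse invariant}
Let $H(A,B)$ be the coefficient of $x^{p-1}$ in $(x^3+Ax+B)^{n/2}$. It has weight $n$ when $A$ and $B$ have weights $4$ and $6$. By Igusa's theorem \cite{Ig}, over $\ol\BF_p$ it is a constant times a product of {\it distinct} factors of the form $A$, $B$, or $A^3-cB^2$ with $c\neq 0$. Together with Euler's identity, this shows that $dH\neq 0$ away from the origin.

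For $p=5,7$ the polynomial $H$ is linear. For $p\geq 11$ it has no linear term. We fix a non-zero pair $(A_*,B_*)\in\BF_p^2$ with $H(A_*,B_*)=0$. It exists because there are supersingular elliptic curves over $\BF_p$.

\begin{lem}\label{contact}\hfill

\noindent{\em (1)} In the space of jets of $(A,B)$ at a point, the condition $\ord H(A,B)\geq pj$ has codimension at least $5j$. The condition that $\ord H(A,B)\geq p$ and that both $A$ and $B$ vanish at the point has codimension at least $6$.

\noindent{\em (2)} Let $W'\subset W$ be an affine subspace obtained by prescribing some of the values of $A$ and $B$ at $\leq d$ points. For $1\leq k\leq d/p$, the locus where $H(A,B)$ is divisible by $\Fr^*G$, for some effective divisor $G$ of degree $k$, has codimension at least $3k$ in $W'$.
\end{lem}

\begin{proof}
(1) Take the generic arc of a component of the locus, and put $\nu=\min(\ord A/4,\ord B/6)$. All the factors of $H$, with at most one exception, have order $\nu$ times their weight. Let $e\geq 0$ be the excess order of the exceptional factor, so that $\ord H=n\nu+e$.

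The component has codimension at least $10\nu+e$. Indeed, if $3\ord A\neq 2\ord B$, the exceptional factor can only be $A$ or $B$, and $\ord A+\ord B\geq 10\nu+e$. Otherwise $\ord A+\ord B=10\nu$, and the first $e$ coefficients of $B$, starting from the leading one, are determined by $A$ up to a common sign. Finally, $10\nu+e\geq \frac5p(n\nu+e)$, and the inequality is strict if $\nu>0$.

(2) Fix $G$. The jets along $\Fr^*G$ and at the prescribed points are independent, since their total length is at most $2d$. By (1) we get codimension at least $5k-2k'$, where $k'$ is the number of prescribed points lying over $G$. Allowing the remaining points of $G$ to move costs at most $k-k'$.
\end{proof}

\ssec{The Hasse--Witt bundle}
For $w\in W$ put $h=H(A,B)\in H^0(Y,\CV)$. When $h\neq 0$, define
$$\CE_w=\CV/\CO_Y\cdot h,\qquad E(w)=\ol\CE_w(1-d).$$
The sheaf $\CE_w$ has rank $n$ and degree $n(d-1)$. Hence
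\begin{equation}\label{torsion}
-\deg E(w)=\tor(\CE_w)=\sum_v\deg(v)\lfloor \ord_v(h)/p\rfloor.
\end{equation}

Suppose that $w$ is the minimal equation of $\CA$. Then $H^2(\CS,\CO_\CS)=H^1(X,\CO(-d))$. Frobenius on this space is pull-back by Frobenius on $X$, followed by multiplication by $h$. Its linearization is therefore the map
$$h:H^1(Y,\CO(-d))\to H^1(Y,\CV(-d)).$$
The bundle $\CV(-d)=\Fr_*\CO(-d)$ has no sections, so the kernel of this map is $H^0(\CE_w(-d))$. Thus
\begin{equation}\label{a number}
a(\CA)=-\deg E(w)+h^0(E(w)(-1)).
\end{equation}
In particular, $\CS$ is ordinary if and only if $E(w)$ is trivial.

\ssec{The main result}
Let $\fF_d\subset W(\BF_q)$ be either the set of all minimal equations with non-zero discriminant, or the subset of semistable ones. Minimality means that there is no place with $\ord A\geq 4$ and $\ord B\geq 6$. Semistability means that $A$ and $B$ have no common zero. The pairs with $ABh=0$ are negligible as $d\to\infty$, and every curve with $AB\neq 0$ is represented by $(q-1)/2$ pairs. So it makes no difference whether we count pairs or curves.

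Choose, independently at each place $v$, a Haar-random pair in $\CO_v^2$, conditioned to be minimal or semistable according to the family. Let $\pi_k$ be the probability that the sum in \eqref{torsion} equals $k$. By Lemma~\ref{contact}(1), the term at $v$ is non-zero with probability $O_p(q_v^{-5})$. Hence $\sum_k\pi_k=1$ and $\pi_0=1-O_p(q^{-4})$.

For a bundle $E=\bigoplus\CO(e_i)$ of rank $n$ and a power $Q$ of $p$, put
\begin{equation}\label{mass}
\fm_Q(E)=\frac{|GL_n(\BF_Q)|}{|\Aut(E)(\BF_Q)|}\prod_{i=1}^{n-1}(1-Q^{-i}).
\end{equation}
By Siegel's mass formula \cite{HN}, the sum of $|\Aut E|^{-1}$ over the bundles of a given degree is $(Q-1)^{-1}Q^{1-n^2}\zeta_Y(2)\cdots\zeta_Y(n)$. It follows that $\fm_Q$ is a probability measure in each degree.

\begin{thm}\label{main}
For every prime $p\geq 5$ there is a number $q_0(p)$ with the following property. Let $q\geq q_0(p)$ be a power of $p$, and let $E$ be a bundle of rank $p-1$ and degree $-k\leq 0$ on $\BP^1$. Then, for either family,
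$$\lim_{d\to\infty}\frac{|\{w\in\fF_d:\ E(w)\simeq E\}|}{|\fF_d|}=\pi_k\,\fm_q(E).$$
\end{thm}

\begin{cor}\label{consequences}
Let $q\geq q_0(p)$.

\noindent{\em (1)} The proportion of curves of height $d$ with $a(\CA)=j$ tends to
$$\sum_{k=0}^{j}\pi_k\sum_{\substack{\deg E=-k\\ h^0(E(-1))=j-k}}\fm_q(E).$$
For $j=0$ this equals $\pi_0\prod_{i=1}^{p-2}(1-q^{-i})$, which for the semistable family is \eqref{ordinary}.

\noindent{\em (2)} The curves with $\mu(\CA)=0$ have lower density at least $\pi_0\prod_{i=1}^{p-2}(1-q^{-i})$.
\end{cor}

\begin{proof}
The limits in Theorem~\ref{main} add up to $1$, so the first formula follows from \eqref{a number}. Over the residue field at $v$ there are $(q_v-1)\sigma_v$ non-zero pairs with $H=0$. At each of them $dH\neq 0$, so a lift has $\ord H\geq p$ with probability $q_v^{1-p}$. This gives \eqref{ordinary}.

For (2) we use Ulmer's formula \cite[Prop.~4.2]{Ul}, which is proved unconditionally for Jacobians in \cite{LLSTT}. In our case it reads
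$$\mu(\CA)=d-1-\sum_{\lambda_i<1}(1-\lambda_i),$$
where the $\lambda_i$ are the $q$-adic valuations of the inverse roots of $L(\CA,T)$. By Katz's congruence formula \cite{Ka}, $L(\CA,T)$ is congruent modulo $p$ to the reversed characteristic polynomial of the $q$-power Frobenius on $H^2(\CS,\CO_\CS)$. If $a(\CA)=0$, then $d-1$ of the $\lambda_i$ vanish. Since $\mu\geq 0$, we get $\mu(\CA)=0$.
\end{proof}

This law is not that of the corank of a large random matrix, which takes the value $j$ with probability about $q^{-j^2}$. Taking for $E$ the sum of $\CO(j)$ and a balanced bundle of degree $-j$, we see that the limiting probability of $a(\CA)=j$ is at least a constant times $q^{-nj}$.

\ssec{The case $p=5$}
This case shows where the weights $\fm_q$ come from. Here $h=2A$ is an arbitrary section of $\CV$. A non-zero $h$, together with an isomorphism $E(w)\simeq E$, amounts to a surjection $\CV\to E(d-1)$ and a non-zero section of its kernel $\CO(k)$. So the number of such $h$ is
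$$(q^{k+1}-1)\,\frac{|\on{Surj}(\CV,E(d-1))|}{|\Aut E|}.$$
The same formula holds for $p=7$. It does not help when $H$ is not linear, and it will not be used in the proof of equidistribution.

\ssec{An estimate over large fields}\label{setup}
Fix $q$, a bundle $E$ of rank $n$ and degree $-k\leq 0$, and an effective divisor $D_0$ on $Y$. Fix also a locally closed $\BG_m$-stable subvariety $\Omega$ of the affine space $H^0(D_0,\CW)$. All of these are defined over $\BF_q$.

For a power $Q$ of $q$, consider the points $w\in W(\BF_Q)$ with $h\neq 0$ and $w|_{D_0}\in\Omega$. Let $Z_E(Q)$ be the number of those with $E(w)\simeq E$, and let $Z_k(Q)$ be the number of those with $\deg E(w)=-k$.

\begin{thm}\label{large field}
Put $\varepsilon=1/(2000p^7)$. For each sufficiently large $d$, as $Q\to\infty$ through the powers of $q$,
$$Z_E(Q)-\fm_Q(E)Z_k(Q)=O(Q^{N-\varepsilon d}).$$
The implied constant may depend on $d$.
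\end{thm}

In Sect.~\ref{fixed} we deduce Theorem~\ref{main} from this estimate. In Sect.~\ref{modifications} we reduce the estimate to three propositions. Sections~\ref{versality} and \ref{local} contain the geometry needed for them, and Sections~\ref{differences} and \ref{mixing} contain their proofs.

\section{Counting over a fixed field}\label{fixed}

In this section we assume Theorem~\ref{large field} and prove Theorem~\ref{main}.

\ssec{}\label{complexity}
A function of $Q=q^j$ has {\it complexity} at most $c$ if it is a sum of at most $c$ terms $\pm\alpha^j$ with $\alpha\in\mathbb C$. Suppose such a function is $O(Q^b)$ as $j\to\infty$. Then every $\alpha$ that remains after cancellation satisfies $|\alpha|\leq q^b$, as one sees from the poles of the generating series. So the value at $Q=q$ is at most $cq^b$ in absolute value.

We use the following theorem of Bombieri \cite{Bo}. The number of points of a subvariety of $\BA^a$, defined by $b$ equations of degree at most $\delta$, has complexity at most $(4\delta+9)^{a+b}$.

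\begin{lem}\label{exponential}
There is a constant $C_p$ such that, for large $d$, the functions $(Q-1)Z_k(Q)$ and $|\Aut(E)(\BF_Q)|\,Z_E(Q)$ have complexity at most $c\,C_p^d$, with $c$ independent of $d$. For the first function the bound is uniform in $k$.
\end{lem}

\begin{proof}
Let $s_0,s_1$ be homogeneous coordinates on $Y$. We have $\tor(\CE_w)=k$ if and only if $h=gh'$, with $0\neq g\in H^0(\CO(k))$ and $h'$ a nowhere vanishing section of $\CV(-k)$. This forces $k\leq d$, and there are $Q-1$ such factorizations.

The section $h'$ is nowhere zero if and only if there are maps $\sigma_0,\sigma_1:\CV(-k)\to\CO(nd)$ with $\sigma_i(h')=s_i^{nd}$. Indeed, $\ol\CE_w$ is globally generated of degree at most $nd$, so $\Ext^1(\ol\CE_w(-k),\CO(nd))=0$. For the same reason the pairs $(\sigma_0,\sigma_1)$ form an affine space whose dimension does not depend on $h'$.

Similarly, for $h\neq 0$, an isomorphism $E(w)\simeq E$ is the same as a surjection $\pi:\CV\to E(d-1)$ with $\pi(h)=0$. The kernel of any such surjection is $\CO(k)$. So for large $d$, surjectivity is equivalent to the existence of maps $\sigma_i:E(d-1)\to\CV(nd)$ with $\pi\sigma_i=s_i^{nd}$, and these again form an affine space of fixed dimension.

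In both cases we have used $O_p(d)$ variables and $O_p(d)$ equations of degree at most $p$. The conditions $g\neq 0$ and $h\neq 0$ are handled by subtraction. Finally, $\Omega$ is a difference of two closed sets, whose equations become quadratic after adding a bounded number of variables. Now apply Bombieri's theorem.
\end{proof}

\ssec{Proof of Theorem~\ref{main}}
Assume that $q^\varepsilon>C_p$. By \eqref{mass} and Lemma~\ref{exponential}, the function $|\Aut(E)(\BF_Q)|\,(Z_E-\fm_Q(E)Z_k)$ has complexity $O(C_p^d)$. So Theorem~\ref{large field} and Sect.~\ref{complexity} give
\begin{equation}\label{at q}
Z_E(q)-\fm_q(E)Z_k(q)=o(q^N)\qquad (d\to\infty).
\end{equation}

Let $\Omega$ express minimality, or semistability, at all places of degree at most $M$. If $A\neq 0$ and the condition fails at another place $v$, then $v$ is a common zero of $A$ and $B$ with $M<\deg v\leq 4d$. Such $w$ have density at most $\sum_{\deg v>M}q_v^{-2}$, which tends to $0$ as $M\to\infty$. The pairs with zero discriminant are negligible. Hence $|\fF_d|/q^N$ has a positive limit, and \eqref{at q} also holds for the counts taken over $\fF_d$.

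It remains to show that the law of the sum \eqref{torsion} on $\fF_d$ tends to $(\pi_k)$. The jets at finitely many places become independent and uniform as $d\to\infty$. So it is enough to bound the density of those $w$ for which $v^p\mid h$ at some place of degree greater than $M$.

The places with $M<\deg v\leq d/p$ contribute $O_p(\sum_{\deg v>M}q_v^{-5})$, by Lemma~\ref{contact}(1). A place of larger degree forces $d/p<\tor(\CE_w)\leq d$. Each of these values of $\tor(\CE_w)$ is taken in codimension at least $3\lfloor d/p\rfloor$, by Lemma~\ref{contact}(2). By Lemma~\ref{exponential} and Sect.~\ref{complexity}, their total density is $O(d\,C_p^d\,q^{-3\lfloor d/p\rfloor})$, which tends to $0$. \qed

\section{Modifications at marked points}\label{modifications}

\ssec{}
From now on we keep the data of Sect.~\ref{setup} and take $d$ large. Put
$$\rho=\Bigl\lfloor \frac d{2p^4}\Bigr\rfloor,\qquad r=\Bigl\lfloor\frac{\rho}{100p^2}\Bigr\rfloor,\qquad R=8r,\qquad m=\Bigl\lfloor\frac r{10n}\Bigr\rfloor.$$
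Then $m\geq\varepsilon d$. Implied constants may now depend on $d$, but not on $Q$ or on choices made over $\BF_Q$.

For large $Q$ choose distinct points $x_1,\dots,x_R\in\BA^1(\BF_Q)$ whose images $y_i\in Y$ lie outside $D_0$. Put $D_1=\sum y_i$. For $J\subset I\subset\{1,\dots,R\}$ define
$$W_{I,J}=\{w:\ A(x_i)=A_*\text{ for }i\in I,\ \ B(x_j)=B_*\text{ for }j\in J\}.$$
For $w\in W_{I,J}$ the form $h$ vanishes at the points $x_j$, $j\in J$. It is therefore a section of
$$\CV^-=\Fr_*\bigl(\CO(nd)(-\textstyle\sum_{j\in J}x_j)\bigr).$$
With $t_j=t-x_j$, the fiber of $\CV^-$ at $y_j$ is $(t_j)/(t_j^{p+1})$. We call a vector in this fiber {\it transversal} if its coefficient of $t_j$ is $1$.

Let $L=(L_j)_{j\in J}$ be subspaces of these fibers, each of dimension at most one. Let $\CV_L\supset\CV^-$ be the sheaf of sections with at most a simple pole at each $y_j$, whose polar part lies in $L_j$. For $h\neq 0$ put
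$$\CE_{w,L}=\CV_L/\CO_Y\cdot h.$$
This sheaf has torsion at $y_j$ if and only if the value of $h$ in the fiber of $\CV^-$ lies in $L_j$. We always have
\begin{equation}\label{sandwich}
\CV(-D_1)\subset\CV_L\subset\CV(D_1).
\end{equation}
The {\it preferred} lines $L^0_j=\langle t_j^p\rangle$ give $\CV_{L^0}=\CV$ and $\CE_{w,L^0}=\CE_w$.

\ssec{}
Define $f(w,L)$ to be $0$ unless $h\neq 0$ and $w|_{D_0}\in\Omega$. In that case put
$$f(w,L)=\mathbf 1\bigl[\,\ol\CE_{w,L}(1-d)\simeq E\,\bigr]-\fm_Q(E)\,\mathbf 1\bigl[\,\deg\ol\CE_{w,L}(1-d)=-k\,\bigr].$$
Let $\Av(I,J,L)$ be the average of $f(w,L)$ over $w\in W_{I,J}(\BF_Q)$, and put $\Av(I,J)=\Av(I,J,L^0)$. Theorem~\ref{large field} will follow from the bound
$$\Av(\emptyset,\emptyset)=O(Q^{-m}).$$

For a function $F$ of finite sets, write $\Delta F(S)=\sum_{S'\subset S}(-1)^{|S|-|S'|}F(S')$. Our first proposition concerns the effect of forcing zeros.

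\begin{prop}\label{values}
Let $F$ be either the function $S\mapsto\Av(S,\emptyset)$, or the function $S\mapsto\Av(I,S)$ on the subsets of a fixed set $I$. Then $\Delta F(S)=O(Q^{-|S|})$.
\end{prop}

The second concerns the effect of changing directions. Fix $J\subset I$ and transversal vectors $\gamma=(\gamma_j)_{j\in J}$ over $\BF_Q$. For $S\subset J$, let $L^{S,\gamma}$ consist of the lines $\langle\gamma_j\rangle$ for $j\in S$ and the preferred lines for $j\notin S$.

\begin{prop}\label{directions}
The function $F(S)=\Av(I,J,L^{S,\gamma})$ satisfies $\Delta F(S)=O(Q^{-|S|/2})$.
\end{prop}

The third says that many random directions produce equidistribution.

\begin{prop}\label{random}
If $|S|\geq r$, the average of $\Av(I,J,L^{S,\gamma})$ over all $\gamma$ is $O(Q^{-m})$.
\end{prop}

We first explain how these give the theorem. We need an elementary fact.

\begin{lem}\label{interpolation}
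Let $F$ be a function on the subsets of a set with $2b$ elements. Suppose that $|F(S)|\leq\delta$ and $|\Delta F(S)|\leq\delta$ whenever $|S|\geq b$. Then $|F(\emptyset)|\leq c(b)\,\delta$.
\end{lem}

\begin{proof}
By linear algebra it suffices to treat $\delta=0$. Then $F$ is a multilinear polynomial of degree less than $b$ in the indicator variables of $S$. It is therefore also such a polynomial in the indicator variables of the complement of $S$. It vanishes whenever at most $b$ of the latter equal $1$, so it is zero.
\end{proof}

\ssec{Proof of Theorem~\ref{large field}}
Let $|J|\geq 2r$. Apply the lemma to the average over $\gamma$ of the function in Proposition~\ref{directions}, restricted to a subset of $J$ with $2r$ elements. Since $r/2\geq m$, Propositions~\ref{directions} and \ref{random} give $\Av(I,J)=O(Q^{-m})$.

Next let $|I|\geq 4r$. Apply the lemma to $S\mapsto\Av(I,S)$, restricted to a subset of $I$ with $4r$ elements. With Proposition~\ref{values} we get $\Av(I,\emptyset)=O(Q^{-m})$.

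A third application, to $S\mapsto\Av(S,\emptyset)$, gives $\Av(\emptyset,\emptyset)=O(Q^{-m})$. \qed

\section{Versality}\label{versality}

In this section and the next we work over $\ol\BF_p$. We show that, outside a locus of large codimension, the sheaves $\CE_w$ move freely even when many jets of $w$ are fixed.

\ssec{}
Let $h\neq 0$. We write $\ol v$ for the image in $\CE_w$ of a section $v$ of $\CV$. Let $\partial:H^0(\CE_w\otimes\omega)\to H^1(\omega)$ be the connecting map of the sequence
$$0\to\CO\to\CV\to\CE_w\to 0.$$
For $\dot w=(\dot A,\dot B)\in H^0(\CW(-b))$ put
$$\dot h=H_A(A,B)\dot A+H_B(A,B)\dot B\in H^0(\CV(-b)).$$
Define
$$\Ann_b(w)=\{\phi:\CE_w\to\CE_w\otimes\omega(b)\ :\ \partial(\phi(\ol{\dot h}))=0\text{ for all }\dot w\in H^0(\CW(-b))\}.$$
This space contains the scalars $H^0(\omega(b))$. Multiplication by a section of $\CO(b')$ maps $\Ann_b(w)$ into $\Ann_{b+b'}(w)$.

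\begin{prop}\label{versal}
There is a closed $\BG_m$-stable subset $\fB\subset W$, of codimension at least $\rho/p^2$, such that every $w\notin\fB$ has the following properties:

\noindent{\em (a)} $ABh\neq 0$ and $\tor(\CE_w)\leq\rho/10$;

\noindent{\em (b)} for $b\leq\rho$, every element of $\Ann_b(w)$ is a scalar at the generic point of $Y$.
\end{prop}

The proof occupies the rest of the section. We intersect the bad locus with a cone of non-minimal equations, on which the problem becomes linear.

\ssec{}\label{bad set}
Let $\fB_1$ be the set of $w$ with $h\neq 0$ and $\dim\Ann_{2\rho}(w)\geq 3\rho$. Over $\{h\neq 0\}$ the sheaves $\CE_w$ form a flat family, so the spaces $\Ann_{2\rho}(w)$ are the fibers of a linear scheme. Hence $\fB_1$ is closed in $\{h\neq 0\}$. It is also $\BG_m$-stable.

If (b) fails, then $\Ann_\rho(w)$ contains an element $\phi$ that is not generically scalar. The scalars and the space $H^0(\CO(\rho))\cdot\phi$ then span a subspace of $\Ann_{2\rho}(w)$ of dimension $(2\rho-1)+(\rho+1)$. So $w\in\fB_1$.

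Let $\fB$ be the union of $\fB_1$ and the locus where (a) fails. The latter is closed, and has the required codimension by Lemma~\ref{contact}(2). It remains to estimate the codimension of $\fB_1$.

\ssec{}
Put $d_0=\lfloor d/2p\rfloor$. We choose a pair $(A_0,B_0)$ of degrees $(4d_0,6d_0)$, and write $h_0,\CV_0,\CE_0,\partial_0$ for the associated objects. We claim that for a general choice, $A_0$ and $B_0$ have no common zero, $\CE_0$ is locally free, and
\begin{equation}\label{no maps}
\Hom(\CE_0,\CV_0(3\rho))=0.
\end{equation}

The first property is clear, and the second follows from Lemma~\ref{contact}(2). For the third, note that $\CV_0$ has spread at most $1$, so $\Hom(\CV_0,\CV_0(3\rho))$ has dimension $p^2(3\rho+1)$. Let $\theta$ be a non-zero element of this space. At a point $y$ where $\theta$ does not vanish, the equation $\theta(h_0)(y)=0$ is a non-trivial condition on the jet of $(A_0,B_0)$ along $\Fr^*y$, because $H$ induces a dominant map on jets. The jets at $\lfloor 4d_0/p\rfloor$ such points are independent. So the locus $\theta(h_0)=0$ has codimension at least $\lfloor 4d_0/p\rfloor>p^2(3\rho+1)$. This proves the claim.

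\begin{lem}\label{linear}
Let $b\leq 3\rho$, and let $\phi_0:\CE_0\to\CE_0\otimes\omega(b)$ satisfy $\partial_0(\phi_0(\ol v))=0$ for all $v\in H^0(\CV_0(-b))$. Then $\phi_0$ is a scalar.
\end{lem}

\begin{proof}
The obstruction to lifting $\phi_0$ to a map $\CV_0\to\CV_0\otimes\omega(b)$ lies in $\Ext^1(\CV_0,\omega(b))$. Under Serre duality it is the functional $v\mapsto\partial_0(\phi_0(\ol v))$, so a lift exists. The lift multiplies $h_0$ by some $c\in H^0(\omega(b))$. After subtracting $c$ it factors through $\CE_0$, and so it vanishes by \eqref{no maps}.
\end{proof}

\ssec{}
Consider the closed irreducible cone
$$\Gamma=\{(u^4A_0,u^6B_0):\ u\in H^0(X,\CO(d-d_0))\}\subset W.$$
For $u\neq 0$, let $d-d_0-e(u)$ be the number of distinct zeros of $u$ at which $h_0$ does not vanish. The condition $e(u)\geq e$ has codimension at least $e$ in $\Gamma$.

\begin{lem}\label{test cone}
If $u\neq 0$ and $e=e(u)\leq\rho/p^2$, then $w=(u^4A_0,u^6B_0)$ does not lie in $\fB_1$.
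\end{lem}

This lemma finishes the proof of Proposition~\ref{versal}. Indeed, each irreducible component of the closure of $\fB_1$ contains the origin. Since $h\neq 0$ on $\Gamma-\{0\}$, the lemma shows that the component meets $\Gamma$ in codimension at least $\rho/p^2$ in $\Gamma$. By the dimension inequality for intersections in affine space, it has at least this codimension in $W$.

\begin{proof}[Proof of Lemma~\ref{test cone}]
We have $h=u^nh_0$. First we show that
\begin{equation}\label{tangent}
\text{for }v\in H^0(\CV_0(-2\rho))\text{ there is }\dot w\in H^0(\CW(-2\rho))\text{ with }\dot h=u^nv.
\end{equation}
Take $\dot w=(u^3\alpha,u^5\beta)$, where $\alpha$ and $\beta$ are forms on $X$ of degrees $d+3d_0-2p\rho$ and $d+5d_0-2p\rho$. The equation to be solved is
$$H_A(A_0,B_0)\,\alpha+H_B(A_0,B_0)\,\beta=uv.$$
Its two coefficients have no common zero. The kernel of the resulting surjection of bundles is a line bundle of degree $d-(n-9)d_0-2p\rho\geq 0$. So a solution exists.

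Multiplication by $u^n$ defines a map $\iota:\CE_0\to\CE_w$. It is generically an isomorphism, and $\partial\circ\iota=\partial_0$. Let $x$ be a zero of $u$ with $h_0(x)\neq 0$. A local section $v$ of $\CV_0$ can be changed by a constant multiple of $h_0$ so that it vanishes at $x$. Then $u^nv$ vanishes at $x$ to order at least $p$. Thus $\iota$ vanishes on the fiber at $\Fr(x)$.

Let $D_u$ be the reduced divisor formed by these points of $Y$. We obtain an inclusion $\CE_0(D_u)\subset\ol\CE_w$, and $\deg\CE_w-\deg\CE_0(D_u)=ne$. So both the colength of this inclusion and $\tor(\CE_w)$ are at most $ne$. Choose non-zero $g,g'\in H^0(\CO(ne))$ such that $g$ kills $\ol\CE_w/\CE_0(D_u)$ and $g'$ kills the torsion of $\CE_w$.

Now let $\phi\in\Ann_{2\rho}(w)$. Modulo torsion, $g\phi$ preserves $\CE_0(D_u)$. Hence there is a map $\phi_0:\CE_0\to\CE_0\otimes\omega(b)$, with $b=2\rho+2ne\leq 3\rho$, such that $\iota\phi_0=gg'\phi\iota$. For $v\in H^0(\CV_0(-b))$, statement \eqref{tangent} gives
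$$\partial_0(\phi_0(\ol v))=\partial(\phi(\ol{u^ngg'v}))=0.$$
By Lemma~\ref{linear}, $\phi$ is generically scalar. It is therefore the sum of an element of $H^0(\omega(2\rho))$ and a map with torsion image. Since $\CE_w$ is locally generated by $p$ elements,
$$\dim\Ann_{2\rho}(w)\leq 2\rho-1+pne<3\rho.\qedhere$$
\end{proof}

\section{Local structure}\label{local}

\ssec{Compactification}\label{compactification}
Define
$$\wh W_{I,J}=\{(z,w)\in\BA^1\times W:\ A(x_i)=z^2A_*\ (i\in I),\ \ B(x_j)=z^3B_*\ (j\in J)\},$$
and give $z$ weight $1$. This is an affine space on which $\BG_m$ acts with positive weights. The quotient $\ol W_{I,J}=(\wh W_{I,J}-0)/\BG_m$ is a projective variety, and it contains $W_{I,J}$ as the locus $z\neq 0$. The sheaves $\CE_{w,L}$ make sense on $\wh W_{I,J}$.

The quotient map is a $\BG_m$-torsor where $AB\neq 0$, and in particular away from $\fB$. The fibers of $z$ are affine subspaces of $W$ of codimension at most $2R$. In each of them, $\fB$ has codimension at least $\rho/p^2-2R\geq 10R$.

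\ssec{}\label{families}
Fix $S\subset J$. For $j\in S$, let $L_j$ run through a pencil of lines, with parameter $\tau_j\in T_j=\BP^1$. For $j\in J-S$, let $L_j$ be fixed. Put $T=\prod_{j\in S}T_j$.

By a {\it coordinate at $x_i$} we mean one of the following maps on $\wh W_{I,J}\times T$: the value $A(x_i)$ if $i\notin I$, the value $B(x_i)$ if $i\notin J$, or the parameter $\tau_i$ if $i\in S$.

Let $\Sigma\subset\wh W_{I,J}\times T$ be the locus where $z\neq 0$, $h\neq 0$, $w|_{D_0}\in\Omega$, and a chosen one of the two conditions in the definition of $f$ holds. It is $\BG_m$-stable. It is locally closed, by semicontinuity of $h^0$ for the twists of $\CE_{w,L}$.

\begin{prop}\label{product}
Let $(z,w,\tau)$ be a point of $\wh W_{I,J}\times T$ with $w\notin\fB$, and put $\CE=\CE_{w,L(\tau)}$.

\noindent{\em (1)} Suppose that $\CE$ has no torsion at $y_i$. Let $c$ be a coordinate at $x_i$, with target $C$. Then there are a smooth map $V\to\wh W_{I,J}\times T$, whose image contains the given point, and a map $g:V\to Z$ with the following properties:
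\begin{itemize}
\item $(g,c):V\to Z\times C$ is smooth;
\item $z$ and all the coordinates other than $c$ factor through $g$;
\item the preimage of $\Sigma$ in $V$ is the preimage of a locally closed subset of $Z$.
\end{itemize}

\noindent{\em (2)} On an \'etale neighborhood $V$ of the point there is a family $\CF$ of vector bundles on $Y$ such that $(z,\BP(\CF)):V\to\BA^1\times\on{Bun}_{PGL_n}$ is smooth. At each point of $V$, the bundle $\CF$ embeds in the corresponding sheaf $\ol\CE_{w',L(\tau')}$ with colength at most $\tor(\CE)$.
\end{prop}

Both statements come from one construction, which we now give.

\ssec{}
Let $G$ be the divisor of zeros of $h$ as a section of $\CV_{L(\tau)}$. By \eqref{sandwich},
$$\deg G=\tor(\CE)\leq\rho/10+R.$$
Choose a basis $e_1,\dots,e_p$ of the family $\CV_L$ on a neighborhood of $G\times\{\tau\}$ in $Y\times T$, and write $h=\sum h^{(a)}e_a$. We arrange that, at the given point, the divisor of $h^{(1)}$ coincides with $G$ near $G$. In the situation of (1) we have $y_i\notin G$, so we may take the basis independent of $\tau_i$.

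Let $V$ classify tuples $(z',w',\tau',P)$, where $P$ is an effective divisor of degree $\deg G$, lying in this neighborhood, with $h^{(1)}|_P=0$. Since $G$ is open and closed in the zero scheme of $h^{(1)}$, the map $V\to\wh W_{I,J}\times T$ is \'etale at $(z,w,\tau,G)$. Shrink $V$ around this point so that the map is \'etale, $P=\on{div}(h^{(1)})$ near $P$, and $h$ has no zeros outside $P$. In the situation of (1), we also keep $P$ disjoint from $y_i$.

Put $D=P+D_0+D_1$. By \eqref{sandwich}, $w'|_D$ determines the restriction $h|_P\in\CV_L|_P$. Let $\CZ_0$ classify tuples $(z',\tau',P,w'|_D)$ satisfying the equations of $\wh W_{I,J}$ and the equation $h^{(1)}|_P=0$. Since $H^1(\CW(-D))=0$, the scheme $V$ is open in an affine bundle over $\CZ_0$, with fibers modeled on $H^0(\CW(-D))$.

\ssec{}
Over $V$ put
$$\CV'=\{v\in\CV_L:\ v^{(1)}|_P=0\},\qquad\CF=\CV'/\CO\cdot h.$$
Near $P$ the sheaf $\CF$ is free on $e_2,\dots,e_p$. Away from $P$ it equals $\CE_{w',L}$. So $\CF$ is a vector bundle with a frame along $P$.

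At a geometric point of $V$, the sheaf $\ol\CE_{w',L}$ is generated inside $\CF(P)$ by $\CF$ and $(h^{(1)})^{-1}\sum_{a\geq 2}h^{(a)}e_a$. It contains $\CF$ with colength at most $\deg G$. It depends only on $\CF$, on the frame up to a unit of $\CO_P$, and on $h|_P$.

Let $\CZ\to\CZ_0$ be the stack of $PGL_n$-bundles on $Y$ with a trivialization along $P$. It is smooth over $\CZ_0$, and $\CF$ defines a map $V\to\CZ$. The degree of $\CF$ is fixed, so $\BP(\CF)$ determines $\CF$. Hence membership in $\Sigma$ depends only on the image in $\CZ$.

\begin{lem}\label{smoothness}
The map $V\to\CZ$ is smooth at $(z,w,\tau,G)$.
\end{lem}

\begin{proof}
Both sides are smooth over $\CZ_0$. So it suffices to show that the Kodaira--Spencer map
$$H^0(\CW(-D))\to H^1\bigl(Y,(\End\CF/\CO)(-G)\bigr)$$
is surjective. By Serre duality, we must show that a traceless map $\phi:\CF\to\CF\otimes\omega(G)$ that annihilates the image is zero.

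Take $\dot w\in H^0(\CW(-3D))$. We have $\CV(-D)\subset\CV'\subset\CV(D)$, so $\dot h$ is a section of $\CV'(-2D)$. Choose local functionals $f_\alpha$ on $\CV'$ with $f_\alpha(h)=1$. The automorphisms $1+\epsilon f_\alpha\otimes\dot h$ carry $h$ to $h+\epsilon\dot h$, and they are the identity along $G$. So the Kodaira--Spencer class of $\dot w$ is the cocycle $(f_\alpha-f_\beta)\otimes\ol{\dot h}$. Up to sign, its pairing with $\phi$ is $\partial'(\phi(\ol{\dot h}))$, where $\partial'$ is the connecting map of $0\to\CO\to\CV'\to\CF\to 0$.

The inclusions above induce maps $\CE_w\to\CF(D)$ and $\CF\to\CE_w(D)$. Composing $\phi$ with them, we obtain a map $\phi':\CE_w\to\CE_w\otimes\omega(3D)$. The sequence
$$0\to\CO(-D)\to\CV'(-D)\to\CF(-D)\to 0$$
maps to the sequences that define $\CE_w$ and $\CF$. Therefore
$$\partial(\phi'(\ol{\dot h}))=\partial'(\phi(\ol{\dot h}))=0.$$
Thus $\phi'\in\Ann_{3\deg D}(w)$. For large $d$ we have $3\deg D\leq\rho$, so Proposition~\ref{versal} shows that $\phi$ is a scalar. Its trace is zero and $p\nmid n$, so $\phi=0$.
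\end{proof}

\ssec{Proof of Proposition~\ref{product}}
Shrink $V$ so that $V\to\CZ$ is smooth. Then $V\to\CZ_0\times\on{Bun}_{PGL_n}$ is smooth. The function $z$ is smooth on $V$, and hence on the image of $V$ in $\CZ_0$. This proves (2).

In the situation of (1), the point $y_i$ is disjoint from $D-y_i$. So $c$ enters neither the equations of $\CZ_0$ nor the restrictions $h|_P$ and $w'|_{D_0}$. We obtain a decomposition $\CZ=\CZ'\times C$ in which $z$, the other coordinates, and membership in $\Sigma$ depend only on the first factor.

Choose a smooth chart $Z\to\CZ'$, replace $V$ by $V\times_{\CZ'}Z$, and replace $Z$ by the image of $V$. A subset of $Z$ with locally closed preimage is then locally closed, because $g$ is open and surjective. \qed

\section{Finite differences}\label{differences}

\ssec{}
In this section we prove Propositions~\ref{values} and \ref{directions}. Since $0\leq\fm_Q(E)\leq 1$, we may replace $f$ by the indicator function of a set $\Sigma$ as in Sect.~\ref{families}. We write $\CK_\Sigma$ for the constant sheaf on its image in $\ol W_{I,J}\times T$, extended by zero. We put $N'=\dim W_{I,J}$.

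By the trace formula and Deligne's theorem \cite{De}, an exponential sum is $O(Q^{b/2})$ if the corresponding compactly supported cohomology vanishes in degrees above $b$. The implied constant is the sum of the Betti numbers. Our choices of marked points, directions and frequencies vary in schemes of finite type, so by constructibility these constants are uniform.

\ssec{Proof of Proposition~\ref{values}}
In the first case we work on $W_{\emptyset,\emptyset}$ with the coordinates $c_i=A(x_i)$. In the second we work on $W_{I,\emptyset}$ with $c_i=B(x_i)$. Denote the space by $W'$, its compactification by $\jmath:W'\to\ol{W'}$, and the prescribed value of $c_i$ by $c_*$.

The number $\Delta F(S)$ is the average over $W'(\BF_Q)$ of
$$f\cdot\prod_{i\in S}\bigl(Q\cdot\mathbf 1[c_i=c_*]-1\bigr)=f\cdot\sum_{\xi\in(\BF_Q^\times)^S}\psi\Bigl(\sum\xi_i(c_i-c_*)\Bigr).$$
So it suffices to show that each $\xi$ contributes $O(Q^{-2|S|})$. In other words, we want the sheaf $\CK=\CK_\Sigma\otimes\CL_\psi(\sum\xi_ic_i)$ to satisfy
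\begin{equation}\label{first vanishing}
H^b_c(W',\CK)=0\quad\text{for }b>2N'-4|S|.
\end{equation}

Consider a boundary point with $w\notin\fB$, at which $\CE_w$ has no torsion at $y_i$ for some $i\in S$. By Proposition~\ref{product}(1), in the smooth topology near this point, $\CK$ has the form $\CK_Z\otimes\CL_\psi(c/z^e)$ on $(Z-\{z=0\})\times\BA^1$. Here $c=\sum\xi_jc_j$ serves as the coordinate on $\BA^1$, and $e$ is $2$ or $3$.

The extension by zero of $\CL_\psi(cy)$ to $\BA^1_c\times\BP^1_y$ is universally locally acyclic over $\BP^1_y$, by a theorem of Katz and Laumon \cite[Th\'eor\`eme~1.3.1.2]{La}. Hence $R\jmath_*\CK$ vanishes at our point.

The remaining boundary points either lie in $\fB$ or satisfy $\ord_{x_i}h\geq p$ for all $i\in S$. At most one value is prescribed at each $x_i$. So by Lemma~\ref{contact}(1) and Sect.~\ref{compactification}, these points form a set of dimension at most $N'-1-4|S|$.

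Since $\jmath$ is affine, the cone of $\jmath_!\CK\to R\jmath_*\CK$ lies in perverse degrees at most $N'$. It is supported on the set just described, so its cohomology vanishes above degree $2N'-1-4|S|$. By Artin's theorem, $H^b(W',\CK)=0$ for $b>N'$. The long exact sequence now gives \eqref{first vanishing}. \qed

\ssec{Iterated vanishing cycles}
For the second proposition we need a general statement. Let $\CX$ be a proper variety over $\ol\BF_p$, and let $T=T_1\times\dots\times T_e$ be a product of projective lines. Fix non-zero $\xi_1,\dots,\xi_e$. Let $\CN_i$ be the sheaf $\CL_\psi(\xi_i\tau_i)$ on $T_i$, extended by zero at $\infty$.

We say that a complex $\CK$ on $\CX\times T$ is {\it $i$-split} at a point if the following holds. There are a smooth map $V\to\CX\times T$ whose image contains the point, and a map $g:V\to Z$, such that the $\tau_j$ with $j\neq i$ factor through $g$, the map $(g,\tau_i)$ is smooth, and
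$$\CK|_V\simeq g^*\CK_Z\otimes\tau_i^*\CN_i$$
for some complex $\CK_Z$ on $Z$.

\begin{lem}\label{iterated}
Let $B_0,\dots,B_e\subset\CX\times T$ be closed subsets such that every fiber of $B_0\cap\dots\cap B_e\to T$ has dimension at most $b$. Suppose that $\CK$ lies in perverse degrees at most $a$, is supported on $B_0$, and is $i$-split outside $B_i$ for $i=1,\dots,e$. Then
$$H^j(\CX\times T,\CK)=0\quad\text{for }j>a+b+2e.$$
\end{lem}

\begin{proof}
For $e=0$ this is the usual bound on perverse cohomological dimension. Let $e>0$, and let $\pi$ be the projection to $T_e$. Consider the following complexes on fibers of $\pi$:
\begin{itemize}
\item the vanishing cycles $\Phi_c(\CK)$, for $c\in\BA^1$;
\item the wild part of the nearby cycles $\Psi_\infty(\CK\otimes\CL_\psi(-\xi_e\tau_e))$, that is, the canonical complement to the invariants of wild inertia;
\item the restriction of $\CK$ to $\pi^{-1}(\infty)$.
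\end{itemize}
The functors $\Phi[-1]$ and $\Psi[-1]$ are t-exact \cite[Sect.~4]{Il}. So the complexes of the first two kinds lie in perverse degrees at most $a-1$. The third lies in perverse degrees at most $a$.

All three vanish wherever $\CK$ is $e$-split, since a constant family is locally acyclic. So they are supported on $B_0\cap B_e$. They remain $i$-split outside $B_i$ for $i<e$, by smooth base change and the K\"unneth formula for nearby cycles \cite[Sect.~4]{Il}.

Put $j_0=a+b+2e-1$. By induction, the complexes of the first two kinds have no cohomology in degrees $\geq j_0-1$, and the third has none in degrees $\geq j_0$.

Let $j\geq j_0$. By proper base change, the sheaf $R^j\pi_*\CK$ is lisse on $\BA^1$ and zero at $\infty$. Moreover, it becomes tame at $\infty$ after tensoring with $\CL_\psi(-\xi_e\tau_e)$. A tame lisse sheaf on $\BA^1$ is constant. So $R^j\pi_*\CK$ is a sum of copies of $\CN_e$, which has no cohomology. The Leray spectral sequence now shows that $H^j(\CX\times T,\CK)=0$ for $j>(j_0-1)+2$.
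\end{proof}

\ssec{Proof of Proposition~\ref{directions}}
Put $e=|S|$. For $j\in S$ take the pencil
$$L_j(\tau_j)=\langle t_j^p+\tau_j(\gamma_j-t_j^p)\rangle,$$
and for $j\in J-S$ take the preferred line. Then $L_j(0)=L_j^0$ and $L_j(1)=\langle\gamma_j\rangle$. For $\tau_j\neq 0$, including $\tau_j=\infty$, the line $L_j(\tau_j)$ is spanned by a transversal vector.

For $\xi\in\BF_Q^S$, let $\wh F(\xi)$ be the average of $\Av(I,J,L(\tau))\,\psi(\sum\xi_j\tau_j)$ over $\tau\in\BF_Q^S$. Fourier inversion gives
$$\Delta F(S)=\sum_\xi\wh F(\xi)\prod_{j\in S}(\psi(-\xi_j)-1).$$
Only those $\xi$ with all $\xi_j\neq 0$ contribute. It suffices to show that $\wh F(\xi)=O(Q^{-3e/2})$ for them.

We apply Lemma~\ref{iterated} to $\CX=\ol W_{I,J}$ and $\CK=\CK_\Sigma\otimes\bigotimes_j\CN_j$, with $a=N'+e$ and $B_0=\CX\times T$. Let $B_j$ be the locus where either $w\in\fB$ or the value of $h$ at $y_j$ lies in $L_j(\tau_j)$. By Proposition~\ref{product}(1), $\CK$ is $j$-split outside $B_j$.

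Fix $\tau$. We claim that the condition $h(y_j)\in L_j(\tau_j)$ has codimension at least $4$ among the allowed jets at $x_j$, both for $z=1$ and for $z=0$. If $z=1$, or if $p\leq 7$, then $dH\neq 0$ at the prescribed value of $(A,B)$. So $h(y_j)\in(t_j)/(t_j^{p+1})$ is a smooth function of the jet, and the codimension is $p-1$. If $z=0$ and $p\geq 11$, then $h\in(t_j^2)$, and the condition forces $\ord_{x_j}h\geq p$. By Lemma~\ref{contact}(1) the codimension is at least $6-2$.

The jets at different marked points are independent, and $\fB$ has codimension at least $10R$. So we may take $b=N'-4e$. The cohomology of $\CK$ then vanishes above degree $2(N'+e)-3e$, which is the required bound. \qed

\section{Proof of Proposition~\ref{random}}\label{mixing}

\ssec{}
A {\it random modification} of a bundle at a point of $Y(\BF_Q)$ is its upper modification along a uniformly random line in the fiber.

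\begin{lem}\label{walk}
Start with a bundle of rank $n$ and spread at most $3m$. Make $b>8nm+2m$ independent random modifications at distinct points. Then the law of the result is within $O_{b,n}(Q^{-m})$ of $\fm_Q$ in total variation.
\end{lem}

\begin{proof}
The splitting types form a Markov chain. Each step carries $\fm_Q$ in one degree to $\fm_Q$ in the next. Indeed, the groupoid of modifications at a point has fibers of the same size $|\BP^{n-1}(\BF_Q)|$ over the source and over the target.

For a splitting type $e_1\geq\dots\geq e_n$, define the potential $\sum_i\max(0,e_1-1-e_i)$. It is at most $n$ times the spread. It vanishes only for the balanced bundle, which is unique in each degree.

An automorphism moves any line in a fiber into one of the summands. So a modification raises one of the $e_i$ by $1$, and it raises the potential by at most $n$. Call a step {\it generic} if the line is not contained in the fiber of $\bigoplus_{e_i>e_n}\CO(e_i)$. This has probability at least $1-Q^{-1}$. A generic step raises $e_n$. It therefore lowers a positive potential by $1$, and it keeps a zero potential equal to zero.

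Run an independent second chain with initial law $\fm_Q$. By \eqref{mass}, $\fm_Q(E')=O(Q^{-h^1(\End E')})$. A type of spread $\sigma$ has $h^1(\End E')\geq\sigma-1$, and there are at most $(\sigma+1)^n$ such types in each degree. So, outside an event of probability $O(Q^{-m})$, the second chain starts with spread at most $3m$, and each chain makes at most $m$ non-generic steps.

In that case the sum of the two potentials starts at most at $6nm$, and its increases add up to at most $2nm$. At least $b-2m>8nm$ times both steps are generic, and then the sum decreases unless it is zero. So it vanishes at some moment, and the two chains meet. The coupling inequality gives the lemma.
\end{proof}

\ssec{}
Let $S\subset J$ with $|S|\geq r$. Let $L^-$ be given by $L^-_j=0$ for $j\in S$, and by the preferred lines for $j\notin S$. Put $\CE^-=\CE_{w,L^-}$. Since $\CV_{L^-}\subset\CV$, we have $\tor(\CE^-)\leq\tor(\CE_w)$.

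We discard those $w\in W_{I,J}$ for which one of the following holds:
\begin{itemize}
\item $w\in\fB$, or $\tor(\CE_w)\geq m$;
\item $h$ has a multiple zero at more than $m$ of the points $x_j$, $j\in S$;
\item the spread of $\ol{\CE^-}$ exceeds $2m$.
\end{itemize}

These loci have codimension at least $m$. For the first, this follows from Sect.~\ref{compactification} and Lemma~\ref{contact}(2). For the second, it holds because $dH\neq 0$ at $(A_*,B_*)$. For the third, apply Proposition~\ref{product}(2) at a point outside the first locus. Where $\ol{\CE^-}$ has spread greater than $2m$, the bundle $\CF$ has spread at least $m+1$. Such bundles have codimension at least $m$ in $\on{Bun}_{PGL_n}$, since the codimension of a splitting type is $h^1(\End)$.

The discarded loci vary constructibly with the marked points. So they contain a proportion $O(Q^{-m})$ of $W_{I,J}(\BF_Q)$.

\ssec{}
Fix a remaining $w$, and let $\gamma$ be random. The bundle $\ol\CE_{w,L^{S,\gamma}}$ is obtained from $\ol{\CE^-}$ by independent upper modifications, each of length at most one, at the points $y_j$, $j\in S$.

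Suppose that $h$ has a simple zero at $x_j$. Then $\CE^-$ is locally free at $y_j$, and its fiber is the quotient of $(t_j)/(t_j^{p+1})$ by the line through $h$. The transversal vectors map bijectively onto this quotient. So the modification at $y_j$ is trivial with probability $Q^{-n}$, and otherwise it is a random modification. Outside an event of probability $O(Q^{-m})$, at most $m$ of these modifications are trivial.

Condition on the set of trivial ones, and on the $\gamma_j$ at the multiple zeros of $h$. Make the modifications at the multiple zeros first. There are at most $m$ of them, so the result has spread at most $3m$. At least $r-2m>8nm+2m$ independent random modifications remain, and Lemma~\ref{walk} applies.

For fixed $w$, the function $f$ depends only on the resulting bundle. It is bounded by $1$, and it has mean zero with respect to $\fm_Q$ in every degree. Its average over $\gamma$ is therefore $O(Q^{-m})$. This proves Proposition~\ref{random}, and completes the proofs of Theorems~\ref{large field} and \ref{main}. \qed

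\end{document}
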